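\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{main}{Main Theorem}

\def\F{\mathcal F}
\def\J{\mathcal J}
\def\Hy{\mathcal H}
\def\D{\mathbb D}
\def\eps{\varepsilon}

\begin{document}

\title[Hyperbolic holonomy and invariant measures]{Hyperbolic holonomy and invariant measures of transversely holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a transversely holomorphic foliation of codimension one on a compact connected manifold falls into one of three cases:

- It preserves a transverse Hermitian metric.

- Its Julia set is a finite union of compact leaves, outside which it is transversely Euclidean.

- Its Julia set is transversely perfect, and the leaves with hyperbolic holonomy are dense in it.

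\noindent As a consequence, Ghys's conjecture on transverse invariant measures holds for measures of full support, and in particular for minimal foliations.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected manifold without boundary. Let $\F$ be a smooth foliation of $M$, with leaves of positive dimension, which is transversely holomorphic of complex codimension one. Its holonomy can behave in two opposite ways. It may preserve a smooth Hermitian metric on the normal bundle. Then $\F$ is called \emph{transversely Hermitian}, and \emph{transversely Euclidean} if the metric is flat. Or some loop in a leaf may have a \emph{hyperbolic} holonomy germ $g$, meaning that $|g'(0)|\neq1$. We call such a leaf \emph{hyperbolic}, and write $\Hy$ for the union of these leaves. A germ $g\neq\mathrm{id}$ with $g'(0)=1$ is called \emph{parabolic}.

Fix a Hermitian metric on the normal bundle. For a path $\gamma$ in a leaf, let $\Lambda(\gamma)$ be the norm of the derivative of its holonomy. The \emph{Fatou set} $\Omega$ consists of the points having a neighbourhood $U$ such that $\Lambda$ is bounded on the leafwise paths starting in $U$. Its complement $\J$ is the \emph{Julia set}, which is closed and saturated. This is a reformulation of Asuke's definition \cite{asu}, itself a variant of that of Ghys, G\'omez-Mont and Saludes \cite{ggs}.

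\begin{main}
Exactly one of the following holds.
\begin{enumerate}
\item $\J$ is empty and $\F$ is transversely Hermitian.
\item $\J$ is a nonempty finite union of compact leaves, each with a hyperbolic or parabolic germ in its holonomy, and $\F$ is transversely Euclidean on $M\setminus\J$. The closure of every leaf meets $\J$, and every transverse invariant measure\footnote{Measures are positive and locally finite. A measure is \emph{diffuse} if it has no atom.} is carried by $\J$.
\item $\J$ is nonempty, has no isolated point in any transversal, and is the closure of the union of the hyperbolic leaves.
\end{enumerate}
\end{main}

This is the counterpart for foliations of the theorem of Fatou and Julia on the density of repelling cycles. Our main application concerns invariant measures.

\begin{cor}\label{ghys}
Let $\mu$ be a nonzero transverse invariant measure. Then $\F$ is transversely Hermitian in each of the following cases:
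\begin{enumerate}
\item[(a)] $\mu$ has full support;
\item[(b)] the support of $\mu$ contains a locally dense leaf;
\item[(c)] $\mu$ is diffuse and the hyperbolic leaves, if there are any, are compact.
\end{enumerate}
In particular, if $\F$ is minimal and has a nonzero transverse invariant measure, it preserves a transverse Hermitian metric of constant curvature.
\end{cor}

The theorem also gives at once a complex version of Sacksteder's theorem \cite{sac}.

\begin{cor}
If no holonomy germ is hyperbolic or parabolic, for instance if $\F$ has no holonomy, then $\F$ is transversely Hermitian.
\end{cor}

Ghys \cite{ghys} conjectured that a diffuse invariant measure always forces an invariant metric, and proved this for transversely affine foliations. Touzet \cite{to} proved it for holomorphic foliations of compact K\"ahler manifolds, by means of the Hodge index theorem. When $\dim M=3$ it can be read off the classification of Brunella and Ghys \cite{br,gh2}. The conjecture makes sense for transversely conformal foliations of any codimension. As recalled in \cite{dk}, it follows from Sacksteder's work in real codimension one, and Tarquini \cite{ta} proved it for minimal foliations of codimension at least three. Corollary \ref{ghys}, applied to the transverse orientation cover, settles the minimal case in the remaining codimension two.

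We do not prove the conjecture in full. What remains is to exclude, in case (3), a diffuse measure whose support is a proper subset of $M$. Thus our results do not contain Touzet's theorem, which needs no assumption on the support.

On the side of hyperbolic holonomy, Deroin and Kleptsyn \cite{dk} showed that a minimal set without invariant measure contains a hyperbolic leaf. Their theorem says nothing when an invariant measure exists, which is the case of interest here.

The proof starts from a metric on a small transversal that avoids the hyperbolic leaves. We pull it back along all leafwise paths, with a penalty exponential in the length of the path, and keep the smallest result. Such envelopes are familiar from weak KAM theory \cite{fa}. The new point is a lower bound for the curvature of the envelope which is \emph{independent of the rate of the penalty} (Lemma \ref{key}). We express it by supporting metrics, as in Ahlfors \cite{ah}. Compactness of subharmonic functions, also used in \cite{to}, then lets us remove the penalty.

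\section{Holonomy along chains}

\subsection{Chains}
Write $\D_s$ for the disc of radius $s$ in $\mathbb C$, and $B_s$ for the Euclidean ball of radius $s$ with the dimension of the leaves. Fix finitely many foliated charts $(p,z)$ with image $B_2\times\D_3$, such that the \emph{boxes} $B_1\times\D_1$ cover $M$. In a chart, $\lambda$ denotes the norm of $\partial/\partial z$ in the normal bundle. A \emph{slice} is a subset $\{p=\mathrm{const}\}$ of a box. If $x$ lies in a box, the map
$$\sigma(\zeta)=(p(x),z(x)+\zeta),\qquad \zeta\in\D_1,$$
is a \emph{standard transversal} at $x$, and we put $\lambda_\sigma=\lambda\circ\sigma$.

Fix a Riemannian metric on $M$, and let $d$ be the distance inside the leaves. After multiplying the metric by a large constant, the leaves have injectivity radius greater than $10$, and compactness gives $r\in(0,1)$ with the following property. Let $d(x,y)\le2$ and let $\sigma,\tau$ be standard transversals at $x,y$. Then the holonomy along the shortest geodesic from $x$ to $y$ is a univalent map $g:\D_r\to\D_1$ with $g(0)=0$. The functions $\log|g'|$ and
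$$c(\zeta)=d\big(\sigma(\zeta),\tau(g(\zeta))\big)^2$$
are uniformly bounded in $C^2(\D_r)$, and $|c-c(0)|\le1$.

The letter $C$ denotes positive constants that may change from line to line. They never depend on the chains, or on the parameters $\delta$ and $k$, introduced below.

\begin{definition}
A \textbf{chain} is a sequence $\gamma=(x_0,\dots,x_n)$, $n\ge1$, of points of a leaf with $d(x_{j-1},x_j)\le2$. Its \textbf{cost} is
$$\ell(\gamma)=\sum_{j=1}^n\big(1+d(x_{j-1},x_j)^2\big).$$
\end{definition}

We identify a chain with the corresponding broken geodesic. Every leafwise path is homotopic in its leaf to a chain. We write $\Lambda_j$ and $\ell_j$ for the values of $\Lambda$ and $\ell$ on $(x_0,\dots,x_j)$, with $\Lambda_0=1$ and $\ell_0=0$. Each step costs between $1$ and $5$.

Choose standard transversals $\sigma_j$ at the points $x_j$. The $j$-th step gives functions $g_j$ and $c_j$ as above. Put $w_j=g_j\circ\dots\circ g_1$ and $w_0=\mathrm{id}$. Where these maps are defined, the points $\sigma_j(w_j(\zeta))$ determine a leafwise path $\gamma^\zeta$, and
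\begin{equation}\label{deform}
\Lambda(\gamma^\zeta)=|w_n'(\zeta)|\,\frac{\lambda_{\sigma_n}(w_n(\zeta))}{\lambda_{\sigma_0}(\zeta)},\qquad
\ell(\gamma^\zeta)=n+\sum_{j=1}^n c_j(w_{j-1}(\zeta)).
\end{equation}
In particular $C^{-1}\Lambda_j\le|w_j'(0)|\le C\Lambda_j$. If the steps of $\gamma$ have length at most $\sqrt2$, then $\gamma^\zeta$ is again a chain. We say that $\gamma$ \emph{carries} a disc $D\ni0$ if every $w_j$ is defined on $D$ and maps it into $\D_r$.

\subsection{The Fatou set}

\begin{lemma}\label{carry}
Let $x\in\Omega$. There are a neighbourhood $U$ of $x$ and $t>0$ such that every chain starting in $U$ carries $\D_t$. On $\D_{t/2}$, the functions $\log|w_j'|$ are then Lipschitz with a constant depending only on $t$.
\end{lemma}

\begin{proof}
For $U$ and $t$ small, $\Lambda$ is bounded by some $A\geq1$ on the paths starting in $\sigma_0(\D_t)$. If $w_{j-1}(\D_t)\subset\D_r$, then $w_j$ is defined on $\D_t$, and $|w_j'|\le CA$ there by (\ref{deform}). The first claim follows by induction once $CAt<r$. The second is Koebe's distortion theorem.
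\end{proof}

\begin{definition}
An \textbf{invariant weight} is a Borel function $f:M\to[0,1]$ such that $f(y)=\Lambda(\gamma)^2f(x)$ for every leafwise path $\gamma$ from $x$ to $y$.
\end{definition}

Equivalently, in each chart $\varphi=f/\lambda^2$ depends only on $z$. Then $|dz|^2/\varphi$ is an invariant metric, possibly infinite, which dominates the reference metric.

\begin{lemma}\label{circle}
Let $f$ be an invariant weight and $\sigma$ a standard transversal at $x$. Put $L(t)=\int_{|\zeta|=t}f(\sigma(\zeta))^{-1/2}|d\zeta|$. If $\liminf_{t\to0}L(t)=0$, then $x\in\Omega$.
\end{lemma}

\begin{proof}
Choose $t$ with both $t$ and $L(t)$ small. Take a chain starting at $\sigma(\zeta_0)$, where $|\zeta_0|<t/2$, and regard the $w_j$ as functions of the coordinate $\zeta$ of $\sigma$. They vanish at $\zeta_0$.

Suppose that $w_{j-1}(\overline{\D_t})\subset\D_r$. Then $w_j$ is defined on $\overline{\D_t}$. Since $f$ is invariant and $f\le1$, we have $|w_j'|\le C(f\circ\sigma)^{-1/2}$. So $w_j(\partial\D_t)$ has length at most $CL(t)<r$. By the maximum principle $w_j(\overline{\D_t})$ has diameter less than $r$, and hence lies in $\D_r$.

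By induction this holds for all $j$, and Cauchy's estimate gives $|w_j'(\zeta_0)|\le2r/t$. Every point near $x$ is joined to $\sigma(\D_{t/2})$ inside a plaque, so $x\in\Omega$.
\end{proof}

\subsection{A closing lemma}
The next argument is a classical one, combining the selection of times of Pliss \cite{pl} with a distortion estimate as in \cite{sac,dk}. We need to keep track of where the hyperbolic leaf passes.

\begin{lemma}\label{closing}
Let $A\subset M\setminus\overline\Hy$ be compact and let $\delta>0$. Then $\Lambda(\gamma)^{-2}e^{-\delta\ell(\gamma)}$ is bounded on the set of chains ending in $A$.
\end{lemma}

\begin{proof}
For such a chain put $S_j=-2\log\Lambda_j-\delta\ell_j$. Then $S_0=0$ and $S_{j+1}\le S_j+C$. Call $j$ \emph{good} if $S_i\ge S_j$ for all $i\ge j$. For $s\in[0,S_n)$, the last index $j$ with $S_j\le s$ is good, and $S_j>s-C$. So if $S_n$ is unbounded, there are chains ending in $A$ with arbitrarily many good indices. Assume this is the case.

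Let $j$ be good and put $w_{ji}=g_i\circ\dots\circ g_{j+1}$ for $i\ge j$. Then $|w_{ji}'(0)|\le C_1e^{-\delta(i-j)/2}$ for a fixed constant $C_1$. If $t$ is small in terms of $\delta$, then $w_{ji}$ is defined on $\D_t$ and
\begin{equation}\label{contract}
|w_{ji}'|\le2C_1e^{-\delta(i-j)/2}\quad\text{on }\D_t .
\end{equation}
Indeed, suppose this holds for the indices before $i$. Then the corresponding images of $\D_t$ lie in $\D_r$, and their diameters have sum at most $Ct/(1-e^{-\delta/2})$. So the oscillation of $\log|w_{ji}'|$ on $\D_t$ is at most $\log2$. We also take $t$ so small that $\sigma(\D_{2C_1t})$ misses $\Hy$ for every standard transversal $\sigma$ at a point of $A$.

By compactness of $M$, we can find a chain ending in $A$ and good indices $j<i$, with $i-j$ as large and $x_j,x_i$ as close as we wish. Let $\pi$ be the projection from $\sigma_i$ to $\sigma_j$ along plaques. By (\ref{contract}), $\pi\circ w_{ji}$ maps $\D_t$ into $\D_{t/2}$, so it has an attracting fixed point $\zeta$. The leaf of $\sigma_j(\zeta)$ is hyperbolic. It contains $\sigma_n(w_{jn}(\zeta))$, which lies in $\sigma_n(\D_{2C_1t})$. This contradicts the choice of $t$.
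\end{proof}

\section{Construction of invariant transverse metrics}

\subsection{The case of an empty Julia set}
This case is known (see \cite{asu}). We include a short proof.

\begin{lemma}\label{empty}
If $\J=\emptyset$, then $\F$ is transversely Hermitian.
\end{lemma}

\begin{proof}
By compactness $\Lambda$ is bounded, and one value of $t$ works everywhere in Lemma \ref{carry}. For a normal vector $v$, let $h(v)$ be the supremum of the norms of its images under holonomy. This is an invariant Hermitian norm, and it is continuous by Lemma \ref{carry}.

To smooth it, fix a small $s>0$. For a point $y$ of a transversal, let $W_y$ be the open $h$-ball of radius $s$ about $y$, with its holes filled in. Holonomy maps and their inverses are defined on discs of a fixed size and preserve $h$, so they permute the domains $W_y$. Let $\psi_y:W_y\to\D_1$ be a Riemann map with $\psi_y(y)=0$. Take a smooth function $\chi\ge0$ on $[0,1)$, supported in $[0,1/4]$, with $\chi(0)>0$. Consider
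$$\Big(\int\chi\big(|\psi_y(z)|^2\big)\,|\psi_y'(z)|^2\,d\mathrm{Area}_h(y)\Big)|dz|^2,$$
where the integrand is zero for $z\notin W_y$. The integrand is Borel in $y$, because the Green function of $W_y$ with pole $y$ is lower semicontinuous in $y$. It is smooth in $z$, with derivatives bounded uniformly in $y$ by Koebe's theorem. The formula therefore defines a smooth positive invariant metric.
\end{proof}

\subsection{Almost invariant metrics}
Let $T$ be a slice, with coordinate $z$. Let $\rho\ge0$ be a nonzero smooth function on $T$ whose support is compact and disjoint from $\overline\Hy$. Let $0<\delta\le1$. The \emph{value} of a chain $\gamma=(x_0,\dots,x_n)$ ending in $T$ is
$$v(\gamma)=\rho(x_n)^2\lambda(x_n)^2\,\Lambda(\gamma)^{-2}e^{-\delta\ell(\gamma)}.$$
Other chains have value $0$. Define
$$f_{\rho,\delta}(x)=\sup\{v(\gamma):\ \gamma\text{ starts at }x\}.$$

Lemma \ref{closing}, applied with $\delta/2$, shows that $v(\gamma)$ is bounded and tends to $0$ uniformly as $n\to\infty$. The chains with $n$ steps ending in the support of $\rho$ form a compact set, on which $v$ is continuous. Hence $f_{\rho,\delta}$ is bounded, nonzero and upper semicontinuous. Where it is positive, the supremum is attained by some chain, which we call \emph{optimal}.

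We say that $(\rho,\delta)$ is \emph{normalized} if $\max f_{\rho,\delta}=1$. This can be arranged by multiplying $\rho$ by a constant. Let $\eps(\rho)$ be the least number such that
$$\rho^2\le\eps(\rho)\quad\text{and}\quad\rho^2\Delta\log\rho\ge-\eps(\rho)\quad\text{on }\{\rho>0\}.$$
Note that $\rho^2\Delta\log\rho=\rho\Delta\rho-|\nabla\rho|^2$ is the curvature of the metric $|dz|^2/\rho^2$.

In the rest of this subsection, $(\rho,\delta)$ is normalized and $f=f_{\rho,\delta}$. We record three facts.

First, we can add a step at the beginning of any chain. Hence
\begin{equation}\label{almost}
f(y)\le e^{5\delta}\Lambda(x,y)^2f(x)\quad\text{whenever }d(x,y)\le2 .
\end{equation}

Second, the steps of an optimal chain have length at most $\sqrt2$. Indeed, cutting a longer step in half lowers the cost and leaves $\Lambda$ unchanged.

Third, let $\gamma$ be optimal at $x$ and put $a_j=f(x)\Lambda_j^2$. For $j<n$, the tail $(x_j,\dots,x_n)$ has value $a_je^{\delta\ell_j}$, and this is at most $f(x_j)$. Therefore
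\begin{equation}\label{pliss}
e^{\delta j}a_j\le f(x_j)\le1\quad(0\le j<n),\qquad a_n\le C\rho(x_n)^2 .
\end{equation}

\begin{lemma}\label{key}
Let $f(x)>0$, let $\sigma$ be a standard transversal at $x$, and put $\varphi=(f\circ\sigma)/\lambda_\sigma^2$. Let $\gamma$ be optimal at $x$. There is a smooth positive function $b$ near $0$ such that $b\le\varphi$, $b(0)=\varphi(0)$ and
$$\Delta b(0)\ \ge\ b(0)\,\Delta\log b(0)\ \ge\ -C\Big(\eps(\rho)+\delta\sum_{j<n}a_j\Big).$$
The constant $C$ does not depend on $\rho$.
\end{lemma}

\begin{proof}
Take $\sigma_0=\sigma$, and take $\sigma_n$ along $T$. For small $\zeta$, the path $\gamma^\zeta$ is a chain from $\sigma(\zeta)$ to $T$. Put $b(\zeta)=v(\gamma^\zeta)/\lambda_\sigma(\zeta)^2$. Then $b\le\varphi$, with equality at $0$. By (\ref{deform}),
\begin{equation}\label{barrier}
b(\zeta)=\rho\big(z(x_n)+w_n(\zeta)\big)^2\,|w_n'(\zeta)|^{-2}\,e^{-\delta\ell(\gamma^\zeta)} .
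\end{equation}
The maps $w_j$ are holomorphic and $\log|w_n'|$ is harmonic. Hence
$$\Delta\log b(0)=2|w_n'(0)|^2\,\Delta\log\rho(x_n)-\delta\sum_{j=1}^n|w_{j-1}'(0)|^2\,\Delta c_j(0).$$
Multiply by $b(0)$ and use $b(0)|w_j'(0)|^2\le Ca_j$. The first term is at least $-C\eps(\rho)$, by the bound on $a_n$ in (\ref{pliss}). The second is at least $-C\delta\sum_{j<n}a_j$. Finally, $\Delta b=b\,(\Delta\log b+|\nabla\log b|^2)$.
\end{proof}

We use this through the following standard criterion. Let $u$ be a finite upper semicontinuous function on a plane domain. Suppose that at every point it is touched from below by a $C^2$ function whose Laplacian at that point is at least $-\kappa$. Then $u+\kappa|z|^2/4$ is subharmonic. Indeed, for $\kappa'>\kappa$ and $h$ harmonic, $u+\kappa'|z|^2/4-h$ has no local maximum.

By (\ref{pliss}), $\delta\sum_{j<n}a_j\le\delta/(1-e^{-\delta})\le2$. At a zero of $f$, the function $0$ touches from below. Consequently
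\begin{equation}\label{subh}
f/\lambda^2+C(1+\eps(\rho))|z|^2\quad\text{is subharmonic on every slice.}
\end{equation}

\subsection{The Euclidean case}

\begin{prop}\label{limit}
Suppose there are normalized pairs $(\rho_k,\delta_k)$ on a slice $T$ such that $\delta_k\to0$, $\eps(\rho_k)\to0$, and $|\nabla\rho_k|$ is uniformly bounded. Then $\F$ satisfies (2) of the Main Theorem.
\end{prop}

\begin{proof}
Put $f_k=f_{\rho_k,\delta_k}$, and $\varphi_k=f_k/\lambda^2$ in each box.

\smallskip
\emph{Step 1: a nonzero invariant weight.} By (\ref{almost}), we have $\varphi_k(p,z)=\varphi_k(0,z)+O(\delta_k)$ uniformly in each box. By (\ref{subh}), the bounded functions $\varphi_k(0,z)+C|z|^2$ are subharmonic. We apply the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{ho}. After passing to a subsequence, $\varphi_k(0,\cdot)$ converges in $L^1_{loc}$, in each box, to a function $\varphi(z)$ such that $\varphi+C|z|^2$ is subharmonic.

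Such a function equals its essential upper limit at every point. So the functions $\lambda^2\varphi$, which agree almost everywhere on overlaps of boxes, agree everywhere. They define an upper semicontinuous invariant weight $f$. Hartogs' lemma, which is part of the same theorem, gives
\begin{equation}\label{hartogs}
\limsup f_k(y_k)\le f(y)\quad\text{whenever }y_k\to y .
\end{equation}
Applying this at maximum points of the $f_k$, we get $\max f=1$. Put $Z=\{f=0\}$.

\smallskip
\emph{Step 2: $M\setminus Z\subset\Omega$.} Let $f(x)>0$, and centre the coordinate $z$ at $x$. The open set $\{\varphi<\varphi(0)/2\}$ is thin at $0$, since $\varphi+C|z|^2$ is subharmonic. An open set which is thin at $0$ misses arbitrarily small circles centred at $0$ \cite[\S5.4]{ra}. On these circles $f$ is bounded below, so $x\in\Omega$ by Lemma \ref{circle}.

\smallskip
\emph{Step 3: $\sqrt\varphi$ is locally Lipschitz on $\Omega$, and $f_k\to f$ uniformly on $M$.} Let $x\in\Omega$, and take $U$ and $t$ from Lemma \ref{carry}. In this step the constants may depend on $t$ and on the bound for $|\nabla\rho_k|$. Let $y,y'\in U$ lie on the same slice, with $\zeta=z(y')-z(y)$ and $s=|\zeta|<t/2$. Assume $f_k(y)>0$, and let $\gamma$ be optimal at $y$. It carries $\D_t$, so $\varphi_k(y')\ge b(\zeta)$, where $b$ is given by (\ref{barrier}) and $\rho_k$ is extended by zero. By Lemma \ref{carry} and (\ref{pliss}),
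$$\rho_k\big(z(x_n)+w_n(\zeta)\big)\ge\rho_k(x_n)-Cs\Lambda_n,\qquad |w_n'(\zeta)|\le e^{Cs}|w_n'(0)|,$$
$$\delta_k\,|\ell(\gamma^\zeta)-\ell(\gamma)|\le Cs\,\delta_k\sum_{j<n}\Lambda_j\le Cs\,f_k(y)^{-1/2}.$$
We claim that $\sqrt{\varphi_k(y')}\ge\sqrt{\varphi_k(y)}-C's$. This is trivial if $\sqrt{\varphi_k(y)}\le Cs$. Otherwise, since $\varphi_k$ is bounded, the three estimates give
$$\sqrt{\varphi_k(y')}\ \ge\ \big(\sqrt{\varphi_k(y)}-Cs\big)\exp\big(-Cs/\sqrt{\varphi_k(y)}\big)\ \ge\ \sqrt{\varphi_k(y)}-2Cs .$$

By symmetry, the functions $\sqrt{\varphi_k}$ are uniformly Lipschitz on the slices near $x$. So $f_k\to f$ locally uniformly on $\Omega$, and $\sqrt\varphi$ is locally Lipschitz there. At a point $y\notin\Omega$ we have $f(y)=0$ by Step 2. Then $f$ is continuous at $y$, and $f_k(y_k)\to0$ whenever $y_k\to y$, by (\ref{hartogs}). Thus $f$ is continuous on $M$, and $\eta_k=\sup|f_k-f|$ tends to $0$.

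\smallskip
\emph{Step 4: $\log\varphi$ is subharmonic.} Fix $\alpha>0$, and let $k$ be so large that $\eta_k<\alpha/2$. Let $f(x)\ge\alpha$, and let $\gamma$ be optimal for $f_k$ at $x$, with $a_j=f_k(x)\Lambda_j^2$. The invariance of $f$ gives $f(x_j)=\Lambda_j^2f(x)$, and in particular $\Lambda_j^2\le1/\alpha$. Put $\eta_k'=(1+1/\alpha)\eta_k$. By (\ref{pliss}), for $j<n$,
$$e^{\delta_kj}a_j\le f_k(x_j)\le\Lambda_j^2f(x)+\eta_k\le a_j+\eta_k' .$$
So $a_j\le\eta_k'/(\delta_kj)$ for $1\le j<n$. Taking the geometric mean with the bound $a_j\le e^{-\delta_kj}$, we obtain
$$\delta_k\sum_{j<n}a_j\le\delta_k+\sqrt{\eta_k'}\int_0^\infty s^{-1/2}e^{-s/2}\,ds .$$
The right-hand side tends to $0$ and does not depend on $x$. By Lemma \ref{key} and the criterion following it, there are $\kappa_k\to0$ such that $\log\varphi_k+\kappa_k|z|^2$ is subharmonic on the part of each slice where $f>\alpha$. By uniform convergence, $\log\varphi$ is subharmonic where $\varphi>0$.

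As $\varphi$ is continuous, in each box $\log\varphi$ is either subharmonic or identically $-\infty$. So each box either meets $Z$ in a nowhere dense set or lies in $Z$. Since $M$ is connected and $f\not\equiv0$, the second case does not occur.

Under a change of chart, $\log\varphi$ changes by a harmonic function. Hence $\nu=\frac1{4\pi}\Delta\log\varphi$ is a transverse invariant measure.

\smallskip
\emph{Step 5: invariant measures are carried by $Z$.} Let $f(x)>0$. Let $\gamma_k$ be optimal for $f_k$ at $x$, with endpoint $y_k$. By (\ref{pliss}),
$$\Lambda(\gamma_k)^2\le C\eps(\rho_k)/f_k(x)\longrightarrow0 .$$
Thus $f(y_k)\to0$, and a subsequence of $y_k$ converges to a point $y\in Z$. In particular $Z$ is nonempty and meets the closure of every leaf.

Let $D$ be a small transverse disc about $x$, disjoint from $Z$. By Step 2 and Lemma \ref{carry}, the holonomy of $\gamma_k$ is defined on $D$, and the diameter of its image tends to $0$. Project these images to a transversal through $y$. They miss $Z$, so they lie in arbitrarily small \emph{punctured} discs about $y$. Therefore every invariant measure vanishes on $D$.

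This applies to $\nu$. So $\log\varphi$ is harmonic outside $Z$, and $|dz|^2/\varphi$ is a flat invariant metric on $M\setminus Z$.

\smallskip
\emph{Step 6: $Z$ is a finite union of compact leaves.} Centre the coordinate $z$ at a point $y\in Z$, and put $\beta=\nu(\{0\})$. We claim that $\beta\ge1$.

Suppose not. Then some disc about $0$ has $\nu$-mass less than $1$. By the Riesz decomposition and Jensen's inequality, $1/\varphi$ is integrable near $0$. By the Cauchy--Schwarz inequality, the function $L$ of Lemma \ref{circle} satisfies $L(t)^2\le Ct\int_{|z|=t}\varphi^{-1}|dz|$. So $L(t)^2/t$ is integrable near $0$, and $\liminf L(t)=0$. Hence $y\in\Omega$. Step 3 now gives $\varphi\le C|z|^2$, which forces $\beta\ge1$, a contradiction.

Since $\nu$ is locally finite, the closed saturated set $Z$ is discrete in every slice. It is therefore a finite union of compact leaves. Near $y$, the function $\log\varphi-2\beta\log|z|$ is harmonic. So the invariant metric is $|\omega|^2$, where $\omega=z^{-\beta}u(z)\,dz$ and $u$ is a holomorphic unit.

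\smallskip
\emph{Step 7: the holonomy of $Z$.} Let $G$ be the holonomy group at $y$. It is finitely generated, since the leaf is compact. Suppose it contains no hyperbolic or parabolic germ. Then the derivative embeds $G$ in the unit circle. We claim that $G$ is linearizable.

This is classical if $G$ is finite. Otherwise $G$ contains a germ $g$ whose multiplier is not a root of unity. Since $g$ preserves $|\omega|$, we have $g^*\omega=c\,\omega$ for a constant $c$. There are three cases.
\begin{itemize}
\item If $\beta=1$, then $\omega=u(0)\,d\xi/\xi$ in some coordinate $\xi$. Comparing residues gives $c=1$, so $g$ is linear in $\xi$.
\item If $\beta$ is not an integer, $\omega$ has a primitive $P$ equal to $z^{1-\beta}$ times a unit. The constant $P\circ g-cP$ is $z^{1-\beta}$ times a holomorphic function, so it is zero. Then $g$ is linear in $\xi=P^{1/(1-\beta)}$.
\item If $\beta\ge2$ is an integer, then $c=g'(0)^{1-\beta}\neq1$, so $\omega$ has no residue. Its meromorphic primitive $P$ can be adjusted by a constant so that $P\circ g=cP$, and we conclude as before.
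\end{itemize}
As $G$ commutes with $g$, it consists of rotations in $\xi$. This proves the claim.

The modulus of the linearizing coordinate then extends to a neighbourhood of the compact leaf, as a function constant along the leaves. Its small positive levels are compact saturated sets disjoint from $Z$. This contradicts Step 5.

So $G$ contains a hyperbolic or parabolic germ. Some Taylor coefficient of its powers is unbounded, so $y\notin\Omega$ by Lemma \ref{carry}. With Step 2 this gives $Z=\J$, and all the assertions of (2) are proved.
\end{proof}

\subsection{End of the proof of the Main Theorem}
The three cases exclude one another. By Lemma \ref{empty}, it suffices to prove (3) when $\J\neq\emptyset$ and (2) fails. Then no sequence as in Proposition \ref{limit} exists.

\smallskip
\emph{Density of the hyperbolic leaves.} Clearly $\overline\Hy\subset\J$. Let $x\notin\overline\Hy$, and let $T$ be a slice through $x$. Choose $\rho$ as above with $\rho(x)>0$, and put $m_\delta=\max f_{\rho,\delta}$. This number increases as $\delta$ decreases. If it tended to infinity as $\delta\to0$, the normalized pairs $(\rho/\sqrt{m_\delta},\delta)$ would satisfy the hypotheses of Proposition \ref{limit}.

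So $m_\delta$ is bounded. Letting $\delta\to0$, we see that $\rho(x_n)^2\Lambda(\gamma)^{-2}$ is bounded on all chains ending in $T$. Reversing the chains, $\Lambda$ is bounded on the paths starting near $x$. Thus $x\in\Omega$, and $\J=\overline\Hy$.

\smallskip
\emph{Absence of isolated points.} Suppose that $x$ is isolated in $\J\cap T$ for some slice $T$. Then $x\in\Hy$. Let $g$ be an attracting holonomy germ at $x$. Choose a linearizing coordinate $\xi$ such that the closed disc $\{|\xi|\le1\}$ lies in $T$ and in the domain of $g$, and meets $\J$ only at $x$. Take a smooth function $\chi\ge0$ supported in $[1,3]$ with $\chi(2)=1$, and put
$$\rho_k=\Big|\xi\,\frac{dz}{d\xi}\Big|\ \chi\Big(-\frac{\log|\xi|}{k}\Big).$$
Then $\rho_k\le Ce^{-k}$ and $|\nabla\rho_k|\le C$. The curvature $\rho_k^2\Delta\log\rho_k$ can be computed in the coordinate $\log\xi$, where it equals $(\chi\chi''-\chi'^2)/k^2$. Hence $\eps(\rho_k)\to0$.

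The point $\xi=e^{-2k}$ is the image, under a power of $g$, of a point $\xi_k$ with $|g'(0)|/2<|\xi_k|\le1/2$. Let $\gamma_k$ be a chain from $\xi_k$ to that point which realizes this power. Choose $\delta_k\le1/k$ with $\delta_k\ell(\gamma_k)\le1$. Since $g$ preserves the vector field $\xi\,\partial/\partial\xi$, the value of $\gamma_k$ is $e^{-\delta_k\ell(\gamma_k)}$ times the squared norm of this field at $\xi_k$. It is thus bounded below independently of $k$.

So normalizing $(\rho_k,\delta_k)$ multiplies $\rho_k$ by a factor which is bounded above. The normalized pairs satisfy the hypotheses of Proposition \ref{limit}, a contradiction. This completes the proof. \qed

\subsection{Proof of Corollary \ref{ghys}}
Let $g$ be an attracting holonomy germ and $D$ a small disc about its fixed point $0$. Then $\mu(D\setminus\{0\})=\mu(g^m(D)\setminus\{0\})$, which tends to $0$. So the interior of the support of $\mu$ misses $\Hy$, and hence misses $\overline\Hy$.

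(a) Here $\Hy$ is empty, which excludes case (3). Case (2) is excluded because $\mu$ is not carried by finitely many compact leaves.

(b) Let $L$ be the locally dense leaf, and let $U$ be the interior of $\overline L$. This is an open saturated set which contains $L$ and lies in the support of $\mu$. Case (2) is again excluded, so $U\subset\Omega$ by the Main Theorem. Take $x\in L$ and a small transverse disc $D\subset U$ about $x$. By Lemma \ref{carry}, every chain starting at $x$ carries $D$ with bounded distortion.

Suppose $\Lambda$ tends to $0$ along a sequence of such chains. Then a subsequence of the images of $D$ shrinks to a point $y$. Given two disjoint open discs in $D$, one of them has infinitely many images which, projected to a transversal at $y$, miss $y$. That disc has measure zero, which is impossible.

So $\Lambda$ is bounded below on these chains. By Koebe's theorem, $U$ contains a transverse disc of fixed radius about every point of $L$. Hence $\overline L=U$, so $U=M$ and (a) applies.

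(c) Case (2) is excluded because $\mu$ is diffuse. In case (3), the set $\overline\Hy$ has no transversely isolated point, so there are infinitely many compact leaves. By a theorem of Brunella and Nicolau \cite{bn}, $\F$ then has a nonconstant transversely meromorphic first integral. No hyperbolic germ preserves such a function, so this case is excluded too.

Finally, if $\F$ is minimal, then $\mu$ has full support and (a) applies. The curvature of the invariant metric is continuous and constant along the leaves, hence constant. \qed

\section{A remark on singular foliations}

Let $S$ be a compact connected complex surface. Let $\F$ be a holomorphic foliation of $S$ whose singular set is nonempty and consists of hyperbolic singularities, that is, nondegenerate ones with a nonreal ratio of eigenvalues. In linearizing coordinates, small spheres about the singular points are transverse to $\F$. Let $S_0$ be the complement of the open balls they bound. Define $\J\subset S_0$ as before, using paths in $S_0$.

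\begin{thm}
One of the following holds.
\begin{enumerate}
\item $\J$ is the intersection of $S_0$ with a compact invariant curve, $\F$ is transversely Euclidean on $S_0\setminus\J$, and there is no nonzero diffuse invariant measure.
\item $\J$ is transversely perfect, and is the closure of the union of the hyperbolic leaves of $S_0$.
\end{enumerate}
\end{thm}

\begin{proof}
Double $S_0$ along its boundary, using a collar given by a vector field tangent to the leaves. This produces a transversely holomorphic foliation of a closed manifold. The folding map onto $S_0$ preserves holonomy, so the Julia sets and the hyperbolic leaves correspond. The separatrices have hyperbolic holonomy, so the double satisfies (2) or (3) of the Main Theorem. A compact leaf of the double meets the spheres along closed orbits of the induced flows. These orbits lie on the separatrices, so the leaf extends to a compact curve in $S$.
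\end{proof}

Touzet \cite{to} observes that no foliation of this kind on a K\"ahler surface is known to have a diffuse invariant measure. By doubling, any example would also contradict the part of Ghys's conjecture left open here.

\begin{thebibliography}{99}
\bibitem{ah} L. V. AHLFORS, {\it An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. {\bf 43} (1938), 359--364.
\bibitem{asu} T. ASUKE, {\it A Fatou-Julia decomposition of transversally holomorphic foliations}, Ann. Inst. Fourier {\bf 60} (2010), 1057--1104.
\bibitem{br} M. BRUNELLA, {\it On transversely holomorphic flows I}, Invent. Math. {\bf 126} (1996), 265--279.
\bibitem{bn} M. BRUNELLA, M. NICOLAU, {\it Sur les hypersurfaces solutions des \'equations de Pfaff}, C. R. Acad. Sci. Paris S\'er. I {\bf 329} (1999), 793--795.
\bibitem{dk} B. DEROIN, V. KLEPTSYN, {\it Random conformal dynamical systems}, Geom. Funct. Anal. {\bf 17} (2007), 1043--1105.
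\bibitem{fa} A. FATHI, {\it Th\'eor\`eme KAM faible et th\'eorie de Mather sur les syst\`emes lagrangiens}, C. R. Acad. Sci. Paris S\'er. I {\bf 324} (1997), 1043--1046.
\bibitem{ghys} \'E. GHYS, {\it Flots transversalement affines et tissus feuillet\'es}, M\'em. Soc. Math. France {\bf 46} (1991), 123--150.
\bibitem{gh2} \'E. GHYS, {\it On transversely holomorphic flows II}, Invent. Math. {\bf 126} (1996), 281--286.
\bibitem{ggs} \'E. GHYS, X. G\'OMEZ-MONT, J. SALUDES, {\it Fatou and Julia components of transversely holomorphic foliations}, Monogr. Enseign. Math. {\bf 38} (2001), 287--319.
\bibitem{ho} L. H\"ORMANDER, {\it The analysis of linear partial differential operators I}, Springer, 2003.
\bibitem{pl} V. A. PLISS, {\it On a conjecture of Smale}, Differ. Uravn. {\bf 8} (1972), 268--282.
\bibitem{ra} T. RANSFORD, {\it Potential theory in the complex plane}, Cambridge University Press, 1995.
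\bibitem{sac} R. SACKSTEDER, {\it Foliations and pseudogroups}, Amer. J. Math. {\bf 87} (1965), 79--102.
\bibitem{ta} C. TARQUINI, {\it Feuilletages conformes}, Ann. Inst. Fourier {\bf 54} (2004), 453--480.
\bibitem{to} F. TOUZET, {\it Feuilletages holomorphes admettant une mesure transverse invariante}, Ann. Fac. Sci. Toulouse Math. {\bf 24} (2015), 523--541.
\end{thebibliography}
\end{document}
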